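\documentclass[oneside,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fD}{\mathfrak D}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\Nm}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
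\DeclareMathOperator{\adj}{adj}

\title{Equidistribution of arithmetic Chern-Simons invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the arithmetic Chern-Simons action is equidistributed in two families ordered by discriminant: unramified cubic characters of quadratic extensions of a number field containing $\mu_3$, and unramified quadratic characters of cubic extensions of any number field. The first case proves the oriented moment conjecture of Sawin and Wood for quadratic extensions and the group $\Z/3\Z$. The second gives equidistribution for the gauge group $A_4$ over imaginary quadratic fields. It also shows that at least $3/4$ of complex cubic fields, and $7/8$ of totally real ones, have no ideal class of order $4$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{The distribution of the Chern-Simons action: introduction and definition}

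This paper determines how the arithmetic Chern-Simons action of \cite{Kim,CKKPY} is distributed in two basic families of number fields. We begin by recalling the action.

Let $F$ be a totally imaginary number field containing $\mu_n$, and fix a generator $\zeta$ of $\mu_n$. Artin-Verdier duality gives an isomorphism
\[
\inv: H^3(\Spec\cO_F,\Z/n\Z)\simeq \tfrac1n\Z/\Z .
\]
For a finite group $G$, a class $c\in H^3(G,\Z/n\Z)$ and a homomorphism $\rho:\pi_1(\Spec\cO_F)\to G$, the action is
\[
CS_c([\rho])=\inv(\rho^*c).
\]
When $G=\Z/n\Z$, the homomorphism is a character $\chi$ of the class group $\Cl_F$. The standard choice of $c$ then gives $\inv(\chi\cup\delta\chi)$, where $\delta$ is the Bockstein map. Let $\eta\in F^\times$ be a Kummer generator of $\chi$, so that $\sigma(\eta^{1/n})=\zeta^{\chi(\sigma)}\eta^{1/n}$. Since $\chi$ is unramified, $(\eta)=\fb_\chi^n$ for a fractional ideal $\fb_\chi$. Up to a universal sign, which will not matter, the action equals
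\begin{equation}\label{eq:def}
CS(\chi):=\tfrac1n\,\chi(\fb_\chi)\in\tfrac1n\Z/\Z
\end{equation}
(Lemma \ref{lem:artin}). Formula \eqref{eq:def} also makes sense for a character of $\Cl_F$ when $n=2$ and $F$ has real places, and there we take it as the definition.

Chung, Kim, Kim, Park and Yoo \cite{CKKPY} computed the action for bundles obtained by base change from a fixed extension of $\Q$, and found Legendre symbols. Infinite families with non-zero invariants for every $n$ were constructed in \cite{BCGKPT}. Densities for real quadratic fields with $n=2$ were obtained in \cite{DKM}, in the setting of genus theory. Meanwhile the action has become part of the Cohen-Lenstra heuristics. Lipnowski, Sawin and Tsimerman \cite{LST} saw that, when roots of unity are present, the class group should be counted together with the pairing $\chi(\fb_{\chi'})$. Sawin and Wood \cite{SW} count unramified extensions together with the whole functional $c\mapsto CS_c([\rho])$, which they call an orientation. Their central conjecture for number fields gives the average number of unramified extensions with a prescribed group and orientation, and the predicted answer does not depend on the orientation. The evidence in these two papers consists of theorems over function fields, numerical data, and non-existence results. To our knowledge, no non-zero moment in their conjectures has been proved over a number field in a case where more than one orientation is possible.

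Without the orientation, two averages are classical. They are that of the $3$-torsion in quadratic extensions, due to Davenport and Heilbronn \cite{DH} and to Datskovsky and Wright \cite{DW}, and that of the $2$-torsion in cubic extensions, due to Bhargava \cite{B1} and to Bhargava, Shankar and Wang \cite{BSW}. We treat both. Fix a number field $k$ containing $\mu_n$, where
\[
(d,n)=(3,3)\qquad\text{or}\qquad(d,n)=(4,2).
\]
Let $K/k$ be an extension of degree $d$ whose Galois closure has group $S_d$. Let $F/k$ be its resolvent field, which has degree $d-1$. Then $K$ determines a character $\chi_K$ of order $n$ of the absolute Galois group of $F$, up to sign. For $d=3$ it cuts out the Galois closure of $K$. For $d=4$ it cuts out the sextic field attached to an unordered pair of conjugates of $K$. If $\chi_K$ is unramified at every place, we put $CS(K)=CS(\chi_K)$. This does not depend on the sign of $\chi_K$.

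For each place $v$ of $k$, let $\Sigma_v$ be a non-empty set of \'etale $k_v$-algebras of degree $d$. We call $\Sigma=(\Sigma_v)$ an \emph{unramified specification} if the following two conditions hold.
\begin{itemize}
\item For every $v$, the condition $K\otimes k_v\in\Sigma_v$ forces $\chi_K$ to be unramified above $v$.
\item For all but finitely many primes $\fp$, the set $\Sigma_\fp$ contains every algebra whose discriminant is not divisible by $\fp^2$.
\end{itemize}
For instance, we may impose nothing except that $\chi_K$ be everywhere unramified. Let $\mathcal F_\Sigma(X)$ be the set of isomorphism classes of $K$ as above with $K\otimes k_v\in\Sigma_v$ for all $v$ and $\Nm\Disc(K/k)\le X$. Here $\Nm$ is the norm to $\Q$. By \cite[Theorem 2]{BSW}, the size of $\mathcal F_\Sigma(X)$ is asymptotic to a positive constant times $X$.

\begin{thm}[The Equidistribution Theorem]\label{thm:main}
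For every unramified specification $\Sigma$ and every $t\in\frac1n\Z/\Z$,
\[
\lim_{X\to\infty}\frac{\#\{K\in\mathcal F_\Sigma(X): CS(K)=t\}}{\#\mathcal F_\Sigma(X)}=\frac1n .
\]
\end{thm}

In particular, no finite amount of local information about $K$ says anything about the value of the action.

Section \ref{sec:orbits} recalls how the fields $K$ are parametrised by orbits of lattice points. In Section \ref{sec:formula} we express the action as a power residue symbol in the coordinates of such a point. The main observation is that one can single out $d-2$ coordinates which do not appear in the denominator of the symbol, and which appear linearly in the numerator. Summing over these coordinates gives a character sum. Its length is about the square root of the modulus when $d=3$, and about the cube root when $d=4$, so the P\'olya-Vinogradov inequality gives nothing. In Section \ref{sec:cancel} we obtain cancellation by the amplification method of Burgess \cite{Bu}, in several variables as in \cite{DL}. We apply it on average over the remaining coordinates, and we work modulo the radical of the denominator, so that no squarefree sieve for the denominator is needed. A precedent for using short character sums to study a self-linking symbol is the work on spins of primes in \cite{FIMR}. Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}.

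Section \ref{sec:app} contains three applications. The first is the conjecture of Sawin and Wood for quadratic extensions and the group $\Z/3\Z$ (Proposition \ref{prop:moment}). The second bounds the frequency of ideal classes of order $4$ and $9$ (Proposition \ref{prop:four}). The third is equidistribution in the original setting of \cite{CKKPY}, namely a non-abelian gauge group over imaginary quadratic fields (Proposition \ref{prop:A4}).

These are results on first moments. They do not determine the full distribution of the class group with its pairing, and we do not treat the gauge group $A_5$, which corresponds to quintic fields.

\section{The distribution of the Chern-Simons action: ideal classes and orbits}\label{sec:orbits}

The following lemma is known; see \cite{BCGKPT,CKKPPY,AC}. We include the short argument.

\begin{lem}\label{lem:artin}
Let $F$ be totally imaginary and contain $\mu_n$. For characters $\chi,\chi':\Cl_F\to\Z/n\Z$ we have $\inv(\delta\chi\cup\chi')=\pm\frac1n\chi(\fb_{\chi'})$, with a sign depending only on conventions.
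\end{lem}

\begin{proof}
We use flat cohomology of $\Spec\cO_F$. By means of $\zeta$, the character $\chi'$ gives a $\mu_n$-torsor, whose line bundle is $\fb_{\chi'}^{\pm1}$. The Cartier dual of the sequence defining $\delta$ is $0\to\mu_n\to\mu_{n^2}\to\mu_n\to0$. Its boundary map $\delta'$ sends a $\mu_n$-torsor to the image of its line bundle under $\Cl_F\to H^2(\Spec\cO_F,\mu_n)$. Now $\delta\chi\cup\chi'=\pm\chi\cup\delta'\chi'$, and the Artin-Verdier pairing of $\chi$ with an ideal class is the Artin symbol.
\end{proof}

The relation between $K$ and $\chi_K$ is classical; see \cite{Hei} for $d=4$. Let $\Cl(F/k)$ be the kernel of the norm $\Cl_F\to\Cl_k$. As $[F:k]$ is prime to $n$, a $\Z/n\Z$-valued character of $\Cl(F/k)$ is the same as a character of $\Cl_F$ trivial on the ideals of $k$. The map $K\mapsto(F,\pm\chi_K)$ is a bijection from the fields $K$ with $\chi_K$ unramified onto the pairs $(F,\pm\chi)$ with $\chi$ a non-zero character of this kind. Here $F$ is quadratic for $d=3$, and cubic and non-Galois for $d=4$. For these fields, $\Disc(K/k)=\Disc(F/k)$.

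Put $\cO=\cO_k$ and $g=[k:\Q]$. Let $V$ be the space of binary cubic forms if $d=3$, and the space of pairs $(A,B)$ of symmetric $3\times3$ matrices if $d=4$. Its discriminant $\Delta$ is a polynomial of degree $\dim V$. Write
\[
V_\infty=V(k\otimes\R),\qquad N=\dim_\R V_\infty,
\]
so that $N=4g$ or $12g$. A point $x$ with $\Delta(x)\ne0$ defines an \'etale algebra $K_x$ of degree $d$. It is the coordinate ring of the zeros of the cubic form, or of the intersection of the conics $A$ and $B$. We call $x\in V(k)$ \emph{generic} if $K_x$ is a field whose Galois closure has group $S_d$. The group $\mathrm{GL}_2$, or a central quotient of $\mathrm{GL}_2\times\mathrm{GL}_3$, acts faithfully on $V$. Geometrically, it acts transitively on $\{\Delta\neq0\}$ with finite stabilisers.

We use the following results of Bhargava, Shankar and Wang.

\begin{thm}[{\cite[\S\S3--5]{BSW}}]\label{thm:BSW}
There are finitely many pairs $(L,\Gamma)$, with $L$ an $\cO$-lattice in $V(k)$ and $\Gamma$ an arithmetic subgroup preserving $L$ and $|\Nm\Delta|$, having the following properties.
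\begin{enumerate}
\item For each prime $\fp$ there is a locally constant condition on the points of $L_\fp$ with $\Delta\ne0$, called maximality. For all but finitely many $\fp$, it holds whenever $\fp^2\nmid\Delta$. The map $x\mapsto K_x$ is a bijection from the $\Gamma$-orbits of generic, everywhere maximal points of $L$, taken over all $(L,\Gamma)$, onto the isomorphism classes of $S_d$-extensions of degree $d$. For such $x$, the ratio $\Nm\Disc(K_x/k)/|\Nm\Delta(x)|$ depends only on $L$.
\item Normalise Lebesgue measure so that $L$ has covolume $1$. The volume $\omega$ of $\Gamma\backslash\{x\in V_\infty:0<|\Nm\Delta(x)|\le1\}$ is finite. The number of orbits of generic $x\in L$ with $|\Nm\Delta(x)|\le X$ is $(\omega+o(1))X$.
\item The number of these orbits for which $\fp^2\mid\Delta(x)$ for some $\fp$ with $\Nm\fp>Z$ is at most $\epsilon(Z)X+o(X)$, where $\epsilon(Z)\to0$ as $Z\to\infty$.
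\end{enumerate}
\end{thm}

After multiplying $L$ by an integer, we may assume that $L\subset V(\cO)$.

\section{Towards equidistribution: the residue symbol formula}\label{sec:formula}

\subsection{General strategy}
We identify $\mu_n$ with a subgroup of $\mathbb C^\times$ by $\zeta\mapsto e^{2\pi i/n}$. In each of the two cases we will specify a non-zero polynomial $\Pi$ on $V$. For $x$ with $\Pi(x)\ne0$ we will write down the resolvent algebra $F_x$, a Kummer generator $\eta_x\in F_x^\times$ of $\pm\chi_{K_x}$, and, when the character is unramified, a fractional ideal $\fc_x$. The formulas will make sense both over $k$ and over each $k_\fp$. Over $k$, the character will take the same value on $\fc_x$ as on the $n$-th root of $(\eta_x)$.

For $x\in V(k_\fp)$ with $\Pi(x)\ne0$ and unramified character, put
\[
\kappa_\fp(x)=\prod_{\fP\mid\fp}\Bigl(\frac{\eta_x}{\fP}\Bigr)^{v_\fP(\fc_x)},
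\qquad\text{where}\quad
\Bigl(\frac{\eta}{\fP}\Bigr)=\frac{\mathrm{Frob}_\fP(\eta^{1/n})}{\eta^{1/n}} .
\]
By Krasner's lemma, $\kappa_\fp$ is locally constant. If $x\in V(k)$ is generic, $\Pi(x)\neq0$, and $\chi_{K_x}$ is everywhere unramified, then \eqref{eq:def} gives
\begin{equation}\label{eq:product}
\exp\bigl(2\pi i\,CS(K_x)\bigr)=\prod_\fp\kappa_\fp(x).
\end{equation}

We will also split the coordinates as $x=(y,z)$, where $z$ consists of $d-2$ of them. We will define a polynomial $R(y)$, a notion of \emph{regular} prime divisor $\fp$ of $R(y)$, and for each such $\fp$ a surjective linear map
\[
\ell_\fp:\cO^{d-2}\longrightarrow\cO/\fp
\]
depending only on $y$. The goal of this section is the following statement.

\begin{prop}[The residue symbol formula]\label{prop:formula}
Let $\fp\nmid6$, and let $y$ be integral with $R(y)\ne0$. Consider the integral points $x=(y,z)$ with $\Pi(x)\ne0$ and $\fp^2\nmid\Delta(x)$.
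\begin{enumerate}
\item If $\fp\nmid R(y)$, then $\kappa_\fp(x)=1$.
\item If $\fp$ is a regular divisor of $R(y)$, then $e_\fp:=v_\fp(R(y))/(d-2)$ is a positive integer. There are a character $\psi_\fp$ of $(\cO/\fp)^\times$ of order $n$, and elements $\gamma_\fp\ne0$ and $\beta_\fp$ of $\cO/\fp$, all independent of $z$, such that $\gamma_\fp\ell_\fp(z)+\beta_\fp\ne0$ and
\[
\kappa_\fp(x)=\psi_\fp\bigl(\gamma_\fp\ell_\fp(z)+\beta_\fp\bigr)^{e_\fp}.
\]
\end{enumerate}
\end{prop}

The character is unramified above $\fp$ for these points, since inertia is either trivial or generated by a transposition.

\subsection{Case 1: binary cubic forms}
Write $x=a_0t_1^3+a_1t_1^2t_2+a_2t_1t_2^2+zt_2^3$ and $y=(a_0,a_1,a_2)$. Put
\[
R=a_1^2-3a_0a_2,\qquad \Theta=2a_1^3-9a_0a_1a_2+27a_0^2z,\qquad \Pi=a_0R\Delta .
\]
We have the classical identity
\begin{equation}\label{eq:syzygy}
\Theta^2+27a_0^2\Delta=4R^3 .
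\end{equation}
As $-3$ is a square in $k$, the algebra $F_x$ is obtained by adjoining $\sqrt{-3\Delta}$. By Cardano's formula we may take
\[
\eta_x=\tfrac12\bigl(\Theta+3a_0\sqrt{-3\Delta}\bigr),
\]
which has trace $\Theta$ and norm $R^3$. Let $\fc_x$ be the cube root of the ideal $(\eta_x)$. A prime divisor $\fp$ of $R(y)$ is regular if $\fp\nmid a_0$, and we put $\ell_\fp(z)=z\bmod\fp$.

\begin{proof}[Proof of Proposition \ref{prop:formula} for $d=3$]
If $\fp\nmid R$, then $\eta_x$ is a unit above $\fp$, which gives (1).

Suppose that $\fp\mid R$ and $\fp\nmid a_0$. Since $\fp^2\nmid\Delta$, identity \eqref{eq:syzygy} shows that $\fp\nmid\Theta$ and that $-3\Delta$ is a non-zero square modulo $\fp$. So $F_x\otimes k_\fp=k_\fp\times k_\fp$. We may write $\eta_x=(\eta_1,\eta_2)$ with $\eta_2\equiv\Theta\bmod\fp$ and $\eta_1=R^3/\eta_2$. Then $\fc_x$ has valuations $(v_\fp(R),0)$, and
\[
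\kappa_\fp(x)=\Bigl(\frac{\Theta}{\fp}\Bigr)^{-v_\fp(R)} .
\]
Finally, $\Theta$ is affine in $z$, with slope $27a_0^2\not\equiv0\bmod\fp$.
\end{proof}

\subsection{Case 2: pairs of conics}
Let $A',B'$ be the upper left $2\times2$ blocks of $A,B$, and write
\[
C=At_1-Bt_2=\begin{pmatrix}C'&\bc\\ \bc^{\mathrm t}&z\end{pmatrix},
\]
where
\[
C'=A't_1-B't_2,\qquad \bc=\ba t_1-\bb t_2,\qquad z=A_{33}t_1-B_{33}t_2 .
\]
Thus $y=(A',B',\ba,\bb)$, and we regard $z=(A_{33},B_{33})$ as a linear form in $(t_1,t_2)$. Define binary forms of degrees $3$, $2$ and $3$ by
\[
f=\det C,\qquad m=\det C',\qquad h=\bc^{\mathrm t}\adj(C')\,\bc .
\]
Up to a power of $2$, the discriminant of $f$ is $\Delta$. Since $f=zm-h$, the resultant
\[
R=\Res(m,f)=\Res(m,h)
\]
depends only on $y$. It is a polynomial of degree $12$. Put $\Pi=\Delta R\det A\det A'$.

We record one fact for repeated use. If $P$ is a root of $m$ with $C'(P)\ne0$, then $C'(P)$ has rank one. If $\mathbf v$ spans its kernel, then $\adj C'(P)$ is a non-zero multiple of $\mathbf v\mathbf v^{\mathrm t}$. Hence
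\begin{equation}\label{eq:square}
h(P)=\lambda\,(\mathbf v\cdot\bc(P))^2,
\end{equation}
where $\lambda\ne0$ depends only on $C'(P)$ and $\mathbf v$. The condition $C'(P)\ne0$ holds at every simple root of $m$.

The algebra $F_x$ is generated by a root $\theta$ of $f(t,1)$. The conic $A\theta-B$ is a pair of lines, each joining two of the four points of $\Spec K_x$. So $\chi_{K_x}$ is the character which permutes these two lines. Restricting the conic to the line on which the third coordinate vanishes, we see that we may take
\[
\eta_x=-m(\theta,1).
\]
Let $\fb$ be the square root of the ideal $(\eta_x)$, let $\fD$ be the different of $F_x/k$, and let $f_1,f_2$ be the partial derivatives of $f$. Put
\[
\fc_x=\fb\,\fD\,\bigl(f_1(\theta,1)\bigr)^{-1}.
\]
By Hecke's theorem \cite[Theorem 176]{Hec}, the absolute different of a number field is a square in its class group. Applying this to $F_x$ and to $k$, we find that the class of $\fD$ is a square. So a quadratic character of the class group takes the same value on $\fc_x$ and $\fb$, as required.

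A prime divisor $\fp$ of $R(y)$ is regular if, modulo $\fp$, the form $m$ has two distinct roots and $h$ vanishes at exactly one of them. This root $P_\fp$ is rational over $\cO/\fp$ because it is unique. Fix coordinates for it, and put $\ell_\fp(z)=z(P_\fp)$.

\begin{proof}[Proof of Proposition \ref{prop:formula} for $d=4$]
First suppose that $\fp$ is regular. The two roots of $m$ lift to $\cO_\fp$. The form $h$ takes a unit value at one of them. At the other, \eqref{eq:square} holds over $\cO_\fp$ with $\lambda$ a unit. So $v_\fp(R)$ is even, and $e_\fp$ is an integer.

Now take any $\fp$ and $x$ as in the proposition. Since $\fp^2\nmid\Delta$, the form $f$ is primitive at $\fp$ and its cubic ring is maximal at $\fp$. The primes $\fP\mid\fp$ of $F_x$ therefore correspond to the distinct irreducible factors of $f$ modulo $\fp$. Put
\[
\theta_\fP=(\theta,1)\ \text{ if }v_\fP(\theta)\ge0,\qquad \theta_\fP=(1,\theta^{-1})\ \text{ otherwise}.
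\]
The different is generated at $\fP$ by $f_1(\theta,1)$ in the first case. In the second case it is generated by $f_2(1,\theta^{-1})=-\theta^{-1}f_1(\theta,1)$. With $s=\min(0,v_\fP(\theta))$, we get
\[
v_\fP(f_1(\theta,1))=v_\fP(\fD)+s,\qquad v_\fP(\eta_x)=v_\fP(m(\theta_\fP))+2s,
\]
and therefore
\[
v_\fP(\fc_x)=\tfrac12v_\fP(m(\theta_\fP)).
\]
Also $v_\fp(R)$ is the sum of the integers $v_\fP(m(\theta_\fP))\ge0$, weighted by residue degrees. This proves (1).

In case (2), the only common root of $f$ and $m$ modulo $\fp$ is $P=P_\fp$. So exactly one prime $\fP$ contributes to $\kappa_\fp(x)$. It has residue field $\cO/\fp$, and $v_\fP(\fc_x)=e_\fp$.

The matrix $C(P)$ over $\cO/\fp$ has rank two. Otherwise $P$ would be a multiple root of $f$ modulo $\fp$, and $f$ would vanish modulo $\fp^2$ at a lift of $P$, which forces $\fp^2\mid\Delta$. So $C(\theta_\fP)$ is the orthogonal sum of a zero form and a unimodular binary form. Its two lines are rational over the completion at $\fP$ exactly when the two lines of $C(P)$ are rational over $\cO/\fp$.

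Let $\mathbf v$ span the kernel of $C'(P)$. By \eqref{eq:square}, $\mathbf v\cdot\bc(P)=0$, so $(\mathbf v,0)$ spans the kernel of $C(P)$. Choose $\mathbf e\in(\cO/\fp)^2$ with $\gamma:=\mathbf e^{\mathrm t}C'(P)\mathbf e\ne0$, and put $\beta=\mathbf e\cdot\bc(P)$. These choices involve only $y$. Modulo its kernel, $C(P)$ has matrix
\[
\begin{pmatrix}\gamma&\beta\\ \beta&z(P)\end{pmatrix}.
\]
Hence $\beta^2-\gamma z(P)$ is non-zero, and $\bigl(\frac{\eta_x}{\fP}\bigr)$ is its quadratic character.
\end{proof}

\section{Cancellation}\label{sec:cancel}

\subsection{Good points}
A $\Z$-basis of $\cO$ gives real coordinates on $V_\infty$. A \emph{box} is a product of intervals in these coordinates. Fix a compact box $\cB$ with non-empty interior, and let $T\to\infty$. Put $r=(d-2)g$, so that $z$ has $r$ integer coordinates and $y$ has $N-r$.

Let $Z$ be a sufficiently large integer, and let $S$ be the set of primes of $k$ above the rational primes $p\le Z$. We call an integral $y$ \emph{good} if $R(y)\ne0$ and the following conditions hold.
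\begin{itemize}
\item[(G1)] For every $p>Z$ dividing $\Nm R(y)$, exactly one prime $\fp\mid p$ divides $R(y)$. This prime is regular and has degree one.
\item[(G2)] The sum of $1/p$ over the primes $p>Z$ dividing $\Nm R(y)$ is at most $1/4$.
\item[(G3)] If $d=3$, then $a_0a_2\ne0$. If $d=4$, then $m$ is irreducible over $k$, and no prime outside $S$ divides both $\det A'$ and $\det B'$.
\end{itemize}

\begin{lem}\label{lem:good}
The number of $x=(y,z)\in V(\cO)\cap T\cB$ with $y$ not good is $O(T^N/Z)+o(T^N)$. The first implied constant is independent of $Z$.
\end{lem}

\begin{proof}
We use Ekedahl's sieve in the form of \cite[Theorem 3.3]{B2}. Let $Y$ be a closed subscheme of affine space over $\Z$ whose generic fibre has codimension at least two. Then the integral points of a box of size $T$ which reduce into $Y$ modulo some $p>Z$ form a proportion $O(1/Z+1/T)$ of all its integral points.

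We first find a subvariety $Y_0$ of codimension at least two in the space of $y$, which accounts for irregular primes and for the last condition in (G3). For $d=3$, take $a_0=a_1=0$. For $d=4$, take the union of the three closed sets
\[
\{\det A'=\det B'=0\},\qquad\{R=\operatorname{disc}m=0\},\qquad\{t_1m,\,t_2m,\,h\text{ are linearly dependent}\}.
\]
The first has codimension two, and it contains the locus $m=0$. The locus where $A'$ and $B'$ are proportional also has codimension two. Away from these two loci, $C'(P)\ne0$ at every root $P$ of $m$. So \eqref{eq:square} shows that $R$ does not vanish identically in $(\ba,\bb)$, and the second set has codimension at least two. At a point of the third set outside the first two, $h$ vanishes at both of the distinct roots of $m$. By \eqref{eq:square}, this imposes two independent linear conditions on $(\ba,\bb)$.

Now restrict scalars to $\Q$, so that over $\overline\Q$ the conjugates $y^\sigma$ are independent variables. Let $Y$ be the locus where some $y^\sigma$ lies in $Y_0$, or where $R(y^\sigma)=R(y^\tau)=0$ for two different embeddings $\sigma,\tau$ of $k$. It is defined over $\Q$ and has codimension at least two. For $Z$ large, any failure of (G1), or of the last condition in (G3), makes $y$ reduce into $Y$ modulo some $p>Z$.

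The conditions $R(y)=0$ and $a_0a_2=0$ hold with density zero. So does the reducibility of $m$, by Hilbert's irreducibility theorem in its quantitative form \cite[Chapter 13]{Se}, because $\operatorname{disc}m$ is not a square as a polynomial.

Finally, for $Z<p\le T$, the proportion of $y$ with $p\mid\Nm R(y)$ is $O(1/p)$. A non-zero value $\Nm R(y)$ has $O(1)$ prime factors larger than $T$. So the mean of the sum in (G2) is $O(1/Z+1/T)$, and Markov's inequality finishes the proof.
\end{proof}

For $x=(y,z)$ with $y$ good, define
\[
J(x)=\prod_{\substack{\fp\notin S,\ \fp\mid R(y)\\ n\nmid e_\fp}}\psi_\fp\bigl(\gamma_\fp\ell_\fp(z)+\beta_\fp\bigr)^{e_\fp},
\]
with the convention $\psi_\fp(0)=0$. Put $J(x)=0$ if $y$ is not good. By Proposition \ref{prop:formula},
\begin{equation}\label{eq:J}
J(x)=\prod_{\fp\notin S}\kappa_\fp(x)
\end{equation}
whenever $y$ is good, $\Pi(x)\ne0$, and $\fp^2\nmid\Delta(x)$ for all $\fp\notin S$.

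Let $\cC$ be a coset of $M\,V(\cO)$ in $V(\cO)$, where $M$ is a positive integer with no prime factor larger than $Z$. If $d=4$, we assume that $\det A'$ is invertible in $k\otimes\R$ throughout $\cB$, and that $v_\fp(\det A')$ is constant on $\cC$ for each $\fp\in S$.

\begin{prop}\label{prop:cancel}
Under these assumptions,
\[
\sum_{x\in\cC\cap T\cB}J(x)\ll T^{N-1/100}.
\]
\end{prop}

For the rest of this section, implied constants may depend on $k,\cB,Z,\cC$ and $\eps$. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line.

\subsection{Amplification}
Fix a good $y$. The set of $z$ with $(y,z)\in\cC\cap T\cB$ has the form $z_0+MI$, where $I$ is the set of integral points of a box in $\cO^{d-2}=\Z^r$ with sides $\asymp T$.

By (G1), we may index the primes $\fp\notin S$ dividing $R(y)$ by the rational primes $p$ below them. Let $Q'$ be the product of all these $p$, and let $Q$ be the product of those with $n\nmid e_p$. The maps $\ell_\fp$ combine to a surjection
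\[
\ell:\Z^r\longrightarrow\Z/Q'\Z .
\]
The characters $\psi_p^{e_p}$ with $p\mid Q$ combine to a primitive character $\psi$ modulo $Q$. As $M$ and the $\gamma_\fp$ are units modulo $\fp$, the sum of $J(y,z)$ over $z$ has the same absolute value as
\[
\mathcal S(y)=\sum_{z\in I}\psi(\ell(z)+\beta)
\]
for some $\beta\in\Z/Q'\Z$.

The product $\prod p^{e_p}$ is at most $|\Nm R(y)|^{1/(d-2)}$. This is $O(T^{2r})$ for $d=3$ and $O(T^{3r})$ for $d=4$. Every $p$ dividing $Q'/Q$ has $e_p\ge2$. Therefore
\begin{equation}\label{eq:size}
Q'\ll T^{3r},\qquad Q'Q^{-1/2}\le\prod p^{e_p/2}\ll T^{3r/2}.
\end{equation}
The second bound is what allows us to ignore the size of the square part of the modulus.

Put
\[
W=T^{3/4},\qquad U=\lceil T^{1/8}\rceil,\qquad j=12r .
\]
Let $\cE(y)$ be the number of solutions of
\begin{equation}\label{eq:cong}
\ell(z_1)\ell(w_2)\equiv\ell(z_2)\ell(w_1)\pmod{Q'}
\end{equation}
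with $z_1,z_2\in I-I$ and $w_1,w_2\in[1,W]^r\cap\Z^r$.

\begin{lem}\label{lem:burgess}
For good $y$,
\[
\mathcal S(y)\ll T^{r-1/8}+T^r\Bigl(\frac{T^{3r/2+\eps}\,\cE(y)}{(TW)^{2r}}\Bigr)^{1/2j}.
\]
\end{lem}

\begin{proof}
Let $\mathcal W$ be the set of $w\in[1,W]^r\cap\Z^r$ for which $\ell(w)$ is a unit. For each $p\mid Q'$, the proportion of $w$ with $p\mid\ell(w)$ is at most $1/p+O(1/W)$. There are $O(\log T)$ such primes. So (G2) gives $\#\mathcal W\asymp W^r$.

Translating $I$ by $uw$, with $1\le u\le U$ and $w\in\mathcal W$, changes $\mathcal S(y)$ by $O(T^{r-1}UW)=O(T^{r-1/8})$. Averaging over $u$ and $w$, we obtain
\[
\mathcal S(y)\ll T^{r-1/8}+\frac1{UW^r}\sum_{s\bmod Q'}\nu(s)\,\Bigl|\sum_{u=1}^U\psi(s+u)\Bigr| .
\]
Here $\nu(s)$ is the number of $(z,w)\in I\times\mathcal W$ with $\ell(z)+\beta\equiv s\,\ell(w)\pmod{Q'}$.

Clearly $\sum\nu(s)\ll(TW)^r$. The sum $\sum\nu(s)^2$ counts solutions of \eqref{eq:cong} with $\ell(z_i)$ replaced by $\ell(z_i)+\beta$, and with $z_i\in I$ and $w_i\in\mathcal W$. For fixed $w_1,w_2$, the difference of two such solutions satisfies \eqref{eq:cong}. Hence $\sum\nu(s)^2\le\cE(y)$.

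For a primitive character to a squarefree modulus $Q$, Burgess's consequence of the Weil bound (\cite{Bu}, \cite[\S12.4]{IK}) states that
\[
\sum_{s\bmod Q}\Bigl|\sum_{u=1}^U\psi(s+u)\Bigr|^{2j}\ll_{j,\eps}Q^\eps\bigl(U^jQ+U^{2j}Q^{1/2}\bigr).
\]
This is trivially true for $Q=1$ as well. The corresponding sum modulo $Q'$ is $Q'/Q$ times as large. By \eqref{eq:size} and the inequality $U^j\ge T^{3r/2}$, it is $O(U^{2j}T^{3r/2+\eps})$. The lemma now follows from H\"older's inequality in the form
\[
\sum\nu a\le\Bigl(\sum\nu\Bigr)^{1-1/j}\Bigl(\sum\nu^2\Bigr)^{1/2j}\Bigl(\sum a^{2j}\Bigr)^{1/2j}.\qedhere
\]
\end{proof}

\subsection{Counting the congruences}
We next show that, on average over $y$, the congruence \eqref{eq:cong} has about as many solutions as the obvious ones with $z_1=z_2$ and $w_1=w_2$. All sums over $y$ run over the good $y$ which occur in $\cC\cap T\cB$. We use the divisor bounds of Appendix \ref{app}.

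When $d=4$, put $m_0=\det A'$. Let $\theta'$ be a root of $m(t,1)$, and let $E=k(\theta')$. By (G3), $E$ is a quadratic extension of $k$. The element $m_0\theta'$ is an algebraic integer.

\begin{lem}\label{lem:level}
Let $R_0\ne0$. If $d=3$, there are $O(T^{g+\eps})$ good $y$ with $R(y)=R_0$. If $d=4$ and $(A',B')$ is fixed, there are $O(T^\eps)$ of them.
\end{lem}

\begin{proof}
For $d=3$, choose $a_1$. Then $3a_0a_2=a_1^2-R_0$ is non-zero by (G3), and Lemma \ref{lem:divisor} applies.

Let $d=4$. The algebraic integer $m_0^3h(\theta',1)$ has norm $m_0^3R_0$ from $E$ to $k$. So it has $O(T^\eps)$ possible values, by Lemma \ref{lem:divisor}. Let $\mathbf v\in E^2$ span the kernel of $A'\theta'-B'$. By \eqref{eq:square}, the quantity $\mathbf v\cdot(\ba\theta'-\bb)$ also has $O(T^\eps)$ possible values.

This quantity defines a surjective $k$-linear map from the space $k^4$ of pairs $(\ba,\bb)$ onto $E$. Its kernel contains the pairs $(A'\mathbf e,B'\mathbf e)$ with $\mathbf e\in k^2$, and by comparing dimensions it consists of them. It remains to bound the number of $\mathbf e$ for which $A'\mathbf e$ and $B'\mathbf e$ are integral with coordinates $O(T)$.

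For such $\mathbf e$, both $(\det A')\mathbf e$ and $(\det B')\mathbf e$ are integral. By (G3) and the assumption on $\cC$, the ideal $(\det A',\det B')$ divides a fixed non-zero ideal. So $\mathbf e$ lies in a fixed lattice. By the assumption on $\cB$, every conjugate of $\det A'$ has size $\gg T^2$. So every conjugate of $\mathbf e$ is $O(1)$, and there are $O(1)$ such $\mathbf e$.
\end{proof}

\begin{lem}\label{lem:energy}
We have $\sum_y\cE(y)\ll T^{N-r+\eps}(TW)^r$.
\end{lem}

\begin{proof}
To a quadruple $(z_1,z_2,w_1,w_2)$ attach the element $\tau\in\cO$ given by
\[
\tau=z_1w_2-z_2w_1\quad(d=3),\qquad \tau=\Res(m,\,z_1w_2-z_2w_1)\quad(d=4).
\]
In the second case the $z_i$ and $w_i$ are linear forms, and $\tau$ depends on $y$ only through $(A',B')$. In both cases, \eqref{eq:cong} implies that every prime outside $S$ which divides $R(y)$ also divides $\tau$.

Fix $y$, and consider the quadruples with $\tau=0$. If $d=3$, they satisfy $z_1w_2=z_2w_1$ in $\cO$. If $d=4$, they satisfy the same equation in $\cO_E$, once each linear form is replaced by its value at $(m_0\theta',m_0)$. This evaluation is injective on linear forms over $k$. The $w_i$ are non-zero. So there are $O(W^{2r})$ solutions with $z_1=0$, as then $z_2=0$. For each choice of $z_1\ne0$ and $w_2$, Lemma \ref{lem:divisor} leaves $O(T^\eps)$ choices of $(z_2,w_1)$. The quadruples with $\tau=0$ therefore contribute $O(T^{N-r+\eps}(TW)^r)$ to the sum.

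Now fix a quadruple, and fix $(A',B')$ as well if $d=4$. Suppose that $\tau\ne0$. If \eqref{eq:cong} holds, then every prime factor of $R(y)$ divides $Z!\,\tau$. By Lemma \ref{lem:divisor}, $R(y)$ has $O(T^\eps)$ possible values. Apply Lemma \ref{lem:level}, and for $d=4$ sum over the $O(T^{6g})$ pairs $(A',B')$. We find that each quadruple is counted with $\tau\ne0$ for $O(T^{N-3r+\eps})$ points $y$, since $N-3r$ equals $g$ or $6g$ respectively. There are $O((TW)^{2r})$ quadruples. Their total contribution is $O(T^{N-r+\eps}W^{2r})$, and $W\le T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
There are $O(T^{N-r})$ points $y$. Sum Lemma \ref{lem:burgess} over them, and apply H\"older's inequality and Lemma \ref{lem:energy}. Since $TW=T^{7/4}$ and $2j=24r$, we get
\[
\sum_y|\mathcal S(y)|\ll T^{N-1/8}+T^N\bigl(T^{3r/2-7r/4+\eps}\bigr)^{1/24r}\ll T^{N-1/96+\eps}.\qedhere
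\]
\end{proof}

\section{Proof of the equidistribution theorem}\label{sec:proof}

Since $n\le3$, the only non-trivial characters of $\frac1n\Z/\Z$ are $t\mapsto e^{\pm2\pi it}$. So it is enough to prove that
\[
\sum_{K\in\mathcal F_\Sigma(X)}\exp\bigl(2\pi i\,CS(K)\bigr)=o(X).
\]
Fix one of the pairs $(L,\Gamma)$ of Theorem \ref{thm:BSW}. For $x\in L$, put $\Phi(x)=\exp(2\pi i\,CS(K_x))$ if $x$ is generic and everywhere maximal and $K_x$ satisfies $\Sigma$. Put $\Phi(x)=0$ otherwise. By Theorem \ref{thm:BSW}(1), we must show that the sum of $\Phi$ over the $\Gamma$-orbits with $|\Nm\Delta|\le X$ is $o(X)$. Fix $\eps>0$, and put $T=X^{1/N}$. We make three choices in turn, and then let $X\to\infty$.

\medskip
\emph{The boxes.} The group $\Gamma$ acts properly discontinuously on the open subset of $V_\infty$ where $\Nm\Delta\ne0$. It acts freely outside a closed set of measure zero. So we can choose a finite union $\Omega$ of disjoint compact boxes such that
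\begin{itemize}
\item $0<|\Nm\Delta|<1$ on $\Omega$, and $\det A'$ is invertible on $\Omega$ if $d=4$;
\item no two distinct points of $\Omega$ are $\Gamma$-equivalent;
\item the volume of $\Omega$ is at least $\omega-\eps$.
\end{itemize}
By Hilbert's irreducibility theorem \cite[Chapter 13]{Se}, all but $o(X)$ points of $L\cap T\Omega$ are generic. They lie in distinct orbits. By Theorem \ref{thm:BSW}(2), they represent all but $(\eps+o(1))X$ of the generic orbits with $|\Nm\Delta|\le X$. So it suffices to estimate the sum of $\Phi$ over $L\cap T\Omega$.

The algebra $K_x\otimes\R$ is constant on each box. We may therefore discard the boxes on which $\Sigma$ fails at an infinite place.

\medskip
\emph{The small primes.} Take $Z$ so large that, for every $\fp\notin S$, we have $\fp\nmid6$ and $L_\fp=V(\cO_\fp)$, and the condition $\fp^2\nmid\Delta(x)$ implies both maximality at $\fp$ and $K_x\otimes k_\fp\in\Sigma_\fp$. Call $x=(y,z)\in L\cap T\Omega$ \emph{exceptional} if one of the following holds:
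\begin{itemize}
\item $x$ is not generic, or $\Pi(x)=0$;
\item $\fp^2\mid\Delta(x)$ for some $\fp\notin S$;
\item $y$ is not good.
\end{itemize}
By Theorem \ref{thm:BSW}(3) and Lemma \ref{lem:good}, we can enlarge $Z$ so that there are at most $(\eps+o(1))X$ exceptional points.

For $\fp\in S$ and $x\in L_\fp$ with $\Pi(x)\ne0$, put $\Phi_\fp(x)=\kappa_\fp(x)$ if $x$ is maximal and satisfies $\Sigma_\fp$, and $\Phi_\fp(x)=0$ otherwise. By \eqref{eq:product} and \eqref{eq:J}, every non-exceptional point satisfies
\begin{equation}\label{eq:factor}
\Phi(x)=J(x)\prod_{\fp\in S}\Phi_\fp(x).
\end{equation}

\medskip
\emph{The cosets.} For $\fp\in S$, the function $\Phi_\fp$ is locally constant on the set $\{\Pi\ne0\}$, which is open and of full measure in $L_\fp$. So is $v_\fp(\det A')$ when $d=4$. We can therefore choose $M$, with no prime factor larger than $Z$, such that $M\,V(\cO)\subset L$ and all these functions are defined and constant on all but a proportion $\eps$ of the cosets of $M\,V(\cO)$ in $L$. The cosets left out contain at most $(\eps\omega+o(1))X$ points of $T\Omega$.

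\medskip
On each remaining coset the product over $S$ in \eqref{eq:factor} is constant, and Proposition \ref{prop:cancel} applies to each box of $\Omega$. We have $|\Phi|\le1$ and $|J|\le1$ at the exceptional points, and there are finitely many cosets and boxes. So the sum of $\Phi$ over all orbits with $|\Nm\Delta|\le X$ has absolute value at most
\[
\bigl((3+\omega)\eps+o(1)\bigr)X .
\]
Since $\eps$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\section{Application}\label{sec:app}

Let $k$ have $r_1$ real places and $r_2$ complex places. Extensions of $k$ are ordered by the norm of their discriminant.

\begin{prop}\label{prop:moment}
\mbox{}
\begin{enumerate}
\item Suppose that $\mu_3\subset k$, and let $t\in\frac13\Z/\Z$. As $F$ runs over the quadratic extensions of $k$, the average number of surjections $\chi:\Cl(F/k)\to\Z/3\Z$ with $CS(\chi)=t$ is $3^{-r_2-1}$.
\item Let $t\in\frac12\Z/\Z$. Let $F$ run over the non-Galois cubic extensions of $k$ in which $a$ given real places split completely and the other real places do not. The average number of surjections $\chi:\Cl(F/k)\to\Z/2\Z$ with $CS(\chi)=t$ is $2^{-r_1-2r_2-a-1}$.
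\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 6]{BSW}, the averages without the condition on $CS(\chi)$ are $3^{-r_2}$ and $2^{-r_1-2r_2-a}$. Now apply Theorem \ref{thm:main}, using the bijection $K\mapsto(F,\pm\chi_K)$ of Section \ref{sec:orbits}, which preserves discriminants.
\end{proof}

The same proof allows local conditions on $F$ at finitely many primes.

\begin{rem}
Take $\Gamma=\Z/2\Z$, acting by inversion on $H=\Z/3\Z$, and let $\nu$ be the number of roots of unity of odd order in $k$. Suppose that $3\mid\nu$. There are three orientations of $H$, and they are distinguished by $CS(\chi)$. The moment conjecture of \cite[\S1.1]{SW}, which is stated for base fields with no unramified extensions, assigns to each of them the average
\[
\frac{|H^\Gamma|\;|H^2(S_3,\Z/\nu\Z)|}{|H^3(S_3,\Z/\nu\Z)|\;|H|^{r_2}}=3^{-r_2-1}.
\]
So part (1) proves this case of the conjecture. The same number is the moment at $\Z/3\Z$ of the distribution predicted in \cite[Conjecture 1.2]{LST}.
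\end{rem}

In \cite[\S6]{CKKPY}, a non-zero Chern-Simons invariant is used to rule out solutions of an embedding problem. Equidistribution turns this principle into a statistical one.

\begin{prop}\label{prop:four}
In the sense of lower density, at least $7/8$ of totally real cubic fields and at least $3/4$ of complex cubic fields have no ideal class of order $4$. At least $17/18$ of the quadratic extensions of $\Q(\mu_3)$ have no ideal class of order $9$.
\end{prop}

\begin{proof}
In each case the base field has class number one. Suppose that $\Cl_F$ has an element of order $n^2$. Then there is a surjection $\Cl_F\to\Z/n^2\Z$. Its reduction $\chi$ modulo $n$ vanishes on the $n$-torsion of $\Cl_F$, which contains $\fb_\chi$. So the $n-1$ non-zero multiples of $\chi$ all have $CS=0$.

By Proposition \ref{prop:moment}, the average number of non-zero characters with $CS=0$ is $1/8$, $1/4$ and $1/9$ in the three cases. Dividing by $n-1$ gives the result, since cyclic cubic fields have density zero.
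\end{proof}

The classical averages alone give $3/4$, $1/2$ and $5/6$, because they cannot distinguish classes of order $n^2$ from classes of order $n$.

Finally we take the gauge group $A_4$, with $n=2$. Let $\chi_1,\chi_2$ be two distinct non-zero characters of the Klein four group $V_4\subset A_4$. Restriction identifies $H^3(A_4,\Z/2\Z)$ with the $A_4$-invariant part of $H^3(V_4,\Z/2\Z)$. Its non-zero elements are
\[
c_1=\chi_1^3+\chi_1^2\chi_2+\chi_2^3,\qquad c_2=\chi_1^3+\chi_1\chi_2^2+\chi_2^3,\qquad c_1+c_2 .
\]

\begin{prop}\label{prop:A4}
Consider the pairs $(E,H)$, where $E$ is an imaginary quadratic field and $H/E$ is an everywhere unramified $A_4$-extension which is Galois over $\Q$. Order them by $|\Disc E|$, and let $\rho:\pi_1(\Spec\cO_E)\to A_4$ be any surjection cutting out $H$. Then $CS_{c_1}([\rho])=CS_{c_2}([\rho])$, and this value is $0$ for half of the pairs and $\frac12$ for the other half.
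\end{prop}

\begin{proof}
The group $\mathrm{Gal}(H/\Q)$ is generated by its inertia subgroups. These have order at most two and meet $A_4$ trivially. So the group is not $A_4\times\Z/2\Z$, and must be $S_4$. The pairs $(E,H)$ thus correspond to the quartic $S_4$-fields $K$ of negative discriminant all of whose non-trivial inertia groups are generated by transpositions. For these fields $\Disc K=\Disc E$, and they are cut out by an unramified specification. By Theorem \ref{thm:main}, it is enough to prove that $CS_{c_i}([\rho])=CS(K)$.

Let $E'$ be the fixed field of $V_4$. It is totally imaginary and has odd degree over $E$, so we may compute the action after restriction to $E'$. Let $F_1,F_2,F_3\subset E'$ be the conjugates of the cubic resolvent of $K$. Let $\eta_i\in F_i$ be the conjugates of a Kummer generator of $\chi_K$, and write $(\eta_i)=\fb_i^2$. The product $\eta_1\eta_2\eta_3$ is a rational square. With a suitable numbering, $\eta_1$ and $\eta_2$ are Kummer generators of $\chi_1$ and $\chi_2$ over $E'$.

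For $n=2$ we have $\delta\chi=\chi^2$. By Lemma \ref{lem:artin}, for $i,l\in\{1,2\}$,
\[
\inv(\chi_i^2\chi_l)=\tfrac12\,\chi_i(\fb_l\cO_{E'})=\tfrac12\,(\operatorname{cor}_{E'/F_l}\chi_i)(\fb_l).
\]
The corestriction has as Kummer generator the norm of $\eta_i$ from $E'$ to $F_l$. This norm is a square if $i=l$, and it is $\eta_l$ times a square if $i\ne l$. Hence
\[
\inv(\chi_1^3)=\inv(\chi_2^3)=0,\qquad \inv(\chi_1^2\chi_2)=\inv(\chi_1\chi_2^2)=CS(K).\qedhere
\]
\end{proof}

\begin{rem}
The classes $c_i$ vanish on the group $(\Z/4\Z)^2\rtimes\Z/3\Z$, which covers $A_4$, because $\chi_1^2$ and $\chi_2^2$ vanish on its Sylow $2$-subgroup. So for at least half of the pairs $(E,H)$, the corresponding embedding problem has no everywhere unramified solution.
\end{rem}

\appendix
\section{Divisors in fields of bounded degree}\label{app}

In Section \ref{sec:cancel} we apply the divisor bound in quadratic extensions of $k$ which vary with $y$. Here is the standard uniform statement that we need. Fix positive numbers $D$ and $C$, and let $T\ge2$. Call an algebraic integer \emph{bounded} if all of its conjugates have absolute value at most $T^C$.

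\begin{lem}\label{lem:divisor}
Let $E$ be a number field of degree at most $D$, and let $\tau\in\cO_E$ be non-zero and bounded. The number of non-zero bounded $\xi\in\cO_E$ all of whose prime factors divide $\tau$ is $O_{C,D,\eps}(T^\eps)$. In particular, $\tau$ has $O_{C,D,\eps}(T^\eps)$ bounded divisors.
\end{lem}

\begin{proof}
The ideal $(\xi)$ has norm at most $T^{CD}$. For any $s>0$, the number of ideals of this size composed of primes dividing $\tau$ is at most
\[
T^{CDs}\prod_{\fP\mid\tau}(1-\Nm\fP^{-s})^{-1}\ll_{D,s}T^{CDs}\,|\Nm\tau|^s\le T^{2CDs}.
\]
Here we used that $(1-\Nm\fP^{-s})^{-1}\le\Nm\fP^s$ for all but $O_{D,s}(1)$ primes of $E$.

Two bounded generators of the same ideal differ by a unit whose logarithmic embedding has size $O(\log T)$. By the theorems of Kronecker and Northcott, the non-zero vectors of the unit lattice have length bounded below in terms of $D$. The number of roots of unity in $E$ is bounded above in terms of $D$. So each ideal has $O((\log T)^D)$ bounded generators.
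\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Ahlqvist and M. Carlson, \emph{The \'etale cohomology ring of the ring of integers of a number field}, arXiv:1803.08437.

\bibitem{B1} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. \textbf{162} (2005), 1031--1063.

\bibitem{B2} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\bibitem{BCGKPT} F. Bleher, T. Chinburg, R. Greenberg, M. Kakde, G. Pappas and M. Taylor, \emph{Cup products in the \'etale cohomology of number fields}, arXiv:1705.07110.

\bibitem{Bu} D. A. Burgess, \emph{On character sums and $L$-series}, Proc. London Math. Soc. (3) \textbf{12} (1962), 193--206.

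\bibitem{CKKPPY} H.-J. Chung, D. Kim, M. Kim, G. Pappas, J. Park and H. Yoo, \emph{Abelian arithmetic Chern-Simons theory and arithmetic linking numbers}, arXiv:1706.03336.

\bibitem{CKKPY} H.-J. Chung, D. Kim, M. Kim, J. Park and H. Yoo, \emph{Arithmetic Chern-Simons theory II}, arXiv:1609.03012.

\bibitem{DW} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. \textbf{386} (1988), 116--138.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971), 405--420.

\bibitem{DL} H. Davenport and D. J. Lewis, \emph{Character sums and primitive roots in finite fields}, Rend. Circ. Mat. Palermo (2) \textbf{12} (1963), 129--136.

\bibitem{DKM} Y. Deng, R. Kurimaru and T. Matsusaka, \emph{Arithmetic Dijkgraaf-Witten invariants for real quadratic fields, quadratic residue graphs, and density formulas}, arXiv:2308.05467.

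\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{Hec} E. Hecke, \emph{Lectures on the theory of algebraic numbers}, Graduate Texts in Mathematics 77, Springer, 1981.

\bibitem{Hei} H. Heilbronn, \emph{On the $2$-classgroup of cubic fields}, in Studies in Pure Mathematics, Academic Press, 1971, 117--119.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem{Kim} M. Kim, \emph{Arithmetic Chern-Simons theory I}, arXiv:1510.05818.

\bibitem{LST} M. Lipnowski, W. Sawin and J. Tsimerman, \emph{Cohen-Lenstra heuristics and bilinear pairings in the presence of roots of unity}, arXiv:2007.12533.

\bibitem{SW} W. Sawin and M. M. Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell-Weil theorem}, Vieweg, 1989.

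\end{thebibliography}
\end{document}
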